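\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}
\newtheorem{proposition}{Proposition}
\newcommand{\SDP}{\textsc{SDP}}
\newcommand{\PSDP}{\textsc{PSDP}}
\newcommand{\tw}{\operatorname{twist}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\title{Fixed-Parameter Tractability of the\\ Planar Shortest Disjoint Paths Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The \textsc{Shortest Disjoint Paths Problem} asks for $k$ vertex-disjoint paths of minimum
total length between $k$ given pairs of terminals. Its complexity for fixed $k\geq 3$ is a
long-standing question, also for planar graphs. The irrelevant vertex technique, which decides
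whether the paths exist, does not respect lengths. We show that in planar graphs it can
nevertheless be read as an inequality between lengths, and that this inequality confines a
shortest solution to a short list of homology classes. We then optimize within each class.
The outcome is a deterministic algorithm that runs in $2^{O(k^2)}\cdot n^{O(1)}$ steps on
planar graphs with unit, or polynomially bounded, integer edge lengths. The dependence on $k$
equals the best one known for merely deciding whether the paths exist.
\end{abstract}

\section{Introduction}

The \textsc{Shortest Disjoint Paths Problem} (\SDP) is the following: \emph{given an
undirected edge-weighted graph and pairs of terminals $(s_1,t_1),\ldots,(s_k,t_k)$, find
vertex-disjoint paths $P_1,\ldots,P_k$ of minimum total weight such that $P_i$ joins $s_i$ to
$t_i$}. Robertson and Seymour~\cite{RS} showed that the existence of such paths can be decided
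in $f(k)\cdot n^3$ steps. Much less is known about their weight. Bj\"orklund and
Husfeldt~\cite{BH} gave a randomized polynomial algorithm for $k=2$. In planar graphs there are
polynomial algorithms when the terminals lie on one or two faces in special
orders~\cite{CS,KS,DIKM}, and \SDP\ is fixed-parameter tractable on rectangular
grids~\cite{MMPS}. Pilipczuk, Stamoulis and W{\l}odarczyk~\cite{PSW} proved fixed-parameter
tractability on planar graphs for the special case where each $P_i$ must itself be a shortest
path. Whether \SDP\ is polynomial on planar graphs for every fixed $k$ is left open
in~\cite{CS,KS,MMPS}. We know of no published algorithm even for $k=3$ and unit weights.

The existence problem is solved with the \emph{irrelevant vertex technique}. For planar graphs,
Adler, Kolliopoulos, Krause, Lokshtanov, Saurabh and Thilikos~\cite{AKKLST} proved that a
solution can be rerouted away from any vertex that is shielded from the terminals by $2^{O(k)}$
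concentric cycles. Combined with the homology method of Schrijver~\cite{Sch}, this gives
algorithms that run in $2^{O(k^2)}\cdot n^{O(1)}$ steps~\cite{LMPSZ,COO}, recently extended to
surfaces~\cite{COW}. Two obstacles prevent this approach from handling weights. An irrelevant
vertex may lie on every shortest solution, so it cannot be deleted. Moreover, Schrijver's
algorithm finds some solution in a given homology class, but not a shortest one.

In this paper we overcome both obstacles. We write $N$ for the total weight of the graph, so
that $N=O(n)$ for unit weights. Our structural result is the following.

\begin{theorem}\label{thm:list}
Given a planar instance of \SDP\ with positive integer weights, one can compute, in
$2^{O(k^2)}\cdot N^{O(1)}$ steps, a list of $(2^k\log N)^{O(k)}$ homology classes such that, if
the instance has a solution, then some shortest solution belongs to a class in the list.
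\end{theorem}

Theorem~\ref{thm:list} is proved in Section~\ref{sec:list}. We apply the rerouting theorem
of~\cite{AKKLST} not to the input graph, but to the union of an unknown shortest solution with
some minimum-cost flows. The theorem implies that the part of a shortest solution enclosed by
$2^{O(k)}$ concentric cycles weighs no more than these cycles. In the union, weight must
therefore grow geometrically across concentric cycles, and so there are few of them. This
determines the solution up to few choices and up to twisting along $2k-3$ curves. The flows
determine the twisting.

In Section~\ref{sec:algo} we optimize within a homology class in $2^{O(k)}\cdot N^{O(1)}$ steps,
and obtain our algorithm.

\begin{theorem}\label{thm:algo}
There is a deterministic algorithm that solves \SDP\ on planar graphs with positive integer
weights of total $N$ in $2^{O(k^2)}\cdot N^{O(1)}$ steps.
\end{theorem}

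For arbitrary non-negative weights, standard scaling turns Theorem~\ref{thm:algo} into a
$(1+\varepsilon)$-approximation in $2^{O(k^2)}\cdot(n/\varepsilon)^{O(1)}$ steps. We do not
obtain an exact algorithm of this speed for weights written in binary.

Several ideas are taken from earlier work. Listing few homology classes, and comparing the
winding of a solution in a ring with that of reference paths, go back to~\cite{CMPP,LMPSZ}.
Lemma~\ref{lem:curves}(c) imitates the proof of Bers' theorem (see~\cite{Bus}).
Section~\ref{sec:algo} relies on Hirai's convexity theory on trees~\cite{Hir}. The passage from
vertex variables to dual flows in Lemma~\ref{lem:odd} is inspired by the treatment of stable
sets on surfaces in~\cite{CFHJW}.

\section{Basic definitions}

We write $a^+=\max(a,0)$ and $a^-=\max(-a,0)$. Plane graphs are drawn on the sphere.

\paragraph{The problem.} We study the following problem.

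\medskip\noindent
\fbox{\begin{minipage}{0.96\textwidth}
\textsc{Planar Shortest Disjoint Paths} (\PSDP)\\
\emph{Input}: A plane graph $G$, weights $w\colon E(G)\to\Z_{\geq1}$ of total $N$, and pairs
$(s_1,t_1),\ldots,(s_k,t_k)$.\\
\emph{Task}: Find vertex-disjoint paths joining $s_i$ to $t_i$, $i=1,\ldots,k$, of minimum total
weight, or report that there are no such paths.
\end{minipage}}

\medskip\noindent
Any family of such paths, of whatever weight, is a \emph{solution}. We assume that $G$ is
connected and $k\geq2$. By attaching pendant edges we also assume that the terminals are distinct
and have degree one. A quantity is \emph{small} if it is at most $(2^k\log N)^{O(1)}$, where the
exponent is an absolute constant. Note that $(2^k\log N)^{O(k)}\leq 2^{O(k^2)}\cdot N$.

We number the edges and give the $i$-th edge the \emph{secondary weight} $2^i$. In
Section~\ref{sec:list}, ties between weighted sums over edges are broken by the same sums taken
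with secondary weights. If there is a solution, there is then a unique best one, and we call it $Q$.

\paragraph{Nests.} A \emph{nest} of size $r$ is a sequence of disjoint cycles that bound closed
discs $D_1\subset\cdots\subset D_r$, where $D_r$ contains no terminal.

\begin{proposition}[\cite{AKKLST}]\label{prop:irr}
There is $r_k=2^{O(k)}$ such that, if a vertex $z$ lies in the innermost disc of a nest of size
$r_k$, then $G$ has a solution if and only if $G-z$ has one.
\end{proposition}

The proof in~\cite{AKKLST} treats tight nests, and every nest can be tightened around $z$. See
also~\cite[Section 2.1]{CMPP}.

\paragraph{Curves.} Let $\Sigma$ be the sphere minus the terminals. Isotopies fix the terminals,
and $i(\cdot,\cdot)$ is the geometric intersection number. Closed curves are simple and, unless
they are cycles of $G$, avoid the vertices. A closed curve is \emph{essential} if it has at least
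two terminals on each side. A \emph{pants decomposition} is a maximal family of disjoint,
pairwise non-isotopic, essential curves. It has $2k-3$ members. The Dehn twist along $\gamma$ is
denoted by $\tau_\gamma$. An \emph{arc system} consists of $k$ disjoint arcs on the sphere, the
$i$-th joining $s_i$ to $t_i$. Every solution is an arc system.

\paragraph{Homology and labellings.} Let $\F_k$ be the free group on
$\mathsf g_1,\ldots,\mathsf g_k$. Given an arc system, read $\mathsf g_i^{\pm1}$ whenever a loop
crosses the $i$-th arc, the sign recording the direction. This defines a homomorphism
$\rho\colon\pi_1(\Sigma)\to\F_k$. Its conjugacy class is the \emph{homology class} of the
system~\cite{Sch}. We write $\|\rho(\gamma)\|$ for the cyclically reduced length of
$\rho(\gamma)$. Twisting along a curve disjoint from $\gamma$ preserves $\|\rho(\gamma)\|$. If
$\rho(\gamma)=1$, then twisting along $\gamma$ preserves the homology class.

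Let $T$ be the Cayley tree of $\F_k$. Its edges have length one, and each has an orientation and
a colour in $\{1,\ldots,k\}$, both invariant under $\F_k$. Let $\tilde G$ be the lift of $G$ to
the universal cover of $\Sigma$. A \emph{$\rho$-labelling} is a map $f$ from the faces of
$\tilde G$ to points of $T$ with $f(\gamma F)=\rho(\gamma)f(F)$ for all $\gamma$ and $F$. Its
\emph{cost} is $\sum_{e\in E(G)}w(e)\dist(f(F_e),f(F'_e))$, where $F_e,F'_e$ are the faces beside
a lift of $e$. It is \emph{valid} if, for each vertex of $\tilde G$, the faces around it are
mapped to the ends of a single edge of $T$.

\begin{observation}\label{obs:lab}
A solution in the class of $\rho$ gives a valid $\rho$-labelling whose cost is its weight. A
valid $\rho$-labelling gives a solution whose weight is at most its cost.
\end{observation}

\begin{proof}
For the first claim, label each face by the word read on the way to it from a base face. For the
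second, give $e$ the colour of the tree edge between $f(F_e)$ and $f(F'_e)$, if these differ. A
non-terminal vertex sees at most one colour, an even number of times. The faces beside the edge
at $s_i$ or $t_i$ differ by the loop around that terminal. This loop translates a line of colour
$i$ by one and moves all other vertices of $T$ further. So that edge has colour $i$, and the
edges of colour $i$ contain an $(s_i,t_i)$-path.
\end{proof}

\paragraph{Twist numbers.} Let $\gamma$ be essential. Let each of $\alpha,\beta$ be a closed
curve or an arc between terminals, with $i(\alpha,\gamma)>0$ and $i(\beta,\gamma)>0$. Choose a
lift of $\gamma$ to the universal cover, and lifts $\tilde\alpha,\tilde\beta$ whose ends it
separates. Then $\tw_\gamma(\alpha,\beta)$ is the signed number of translates
$\gamma^j\tilde\beta$ that separate the ends of $\tilde\alpha$. For explicitly drawn curves it is
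computed in polynomial time by testing these translates.

\begin{proposition}[see {\cite[Section 2.4]{MM}}]\label{prop:twist}
The following hold up to an absolute additive constant. The number $\tw_\gamma(\alpha,\beta)$
does not depend on the lifts, is antisymmetric, and has absolute value at most $i(\alpha,\beta)$.
Also $\tw_\gamma(\alpha,\beta)=\tw_\gamma(\alpha,\mu)+\tw_\gamma(\mu,\beta)$. If $\tau$ is a
product of twists along disjoint non-isotopic curves, including $\gamma$ with exponent $t$, then
$\tw_\gamma(\tau\alpha,\alpha)=t$.
\end{proposition}

\section{Homology classes of shortest solutions}\label{sec:list}

This section proves Theorem~\ref{thm:list}. We assume throughout that a solution exists. We bound
the size of nests in Subsection~\ref{sub:nest} and draw topological consequences in
Subsections~\ref{sub:curves} and~\ref{sub:twist}. The list is built in Subsection~\ref{sub:list}.

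\subsection{Bounding the size of nests}\label{sub:nest}

We first introduce the objects with which $Q$ will be compared.

\paragraph{Reference flows.} Let $u,v$ be terminals and $m\geq1$. The \emph{reference flow} for
$(u,v,m)$ is an integer $(u,v)$-flow $\Lambda$ of value $m$ that minimizes
\[
\sum_e w(e)|\Lambda(e)|+(N+1)\sum_z(\operatorname{load}(z)-1)^+ .
\]
Here $z$ ranges over the non-terminal vertices, and $\operatorname{load}(z)$ is the amount
entering $z$. Finding $\Lambda$ is a minimum-cost flow problem. The flow $\Lambda$ is acyclic, so
all loads are at most $m$. For $m=1$ it is a shortest path.

\paragraph{Potentials.} Lift $G$ to the universal cover of the sphere minus $\{u,v\}$. A
\emph{potential} is an integer function $y$ on the lifted faces that increases by $m$ with each
turn around $u$. Let $\Delta y(e)$ be its jump across $e$, and let $\osc_z y$ be the difference
between its largest and smallest value around a lift of $z$. The \emph{cost} of $y$ is
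\[
\sum_e w(e)|\Delta y(e)|+(N+1)\sum_z(\osc_z y-1)^+ .
\]
A flow defines a potential whose jumps are the flow values. Conversely, the boundary of
$\{y\geq j\}$ contains a directed \emph{level path} from $u$ to $v$.

\begin{observation}\label{obs:pot}
The potential of a reference flow has minimum cost.
\end{observation}

\begin{proof}
The potential of a flow satisfies $\osc_z y\leq\operatorname{load}(z)$. Given any potential $y$,
the sum of level paths for $j=1,\ldots,m$ is a flow that sends at most $|\Delta y(e)|$ through
$e$ and has load at most $\osc_z y$ at $z$.
\end{proof}

\begin{lemma}\label{lem:nest}
Let $H$ be the union of $Q$ and the supports of $p\geq1$ reference flows of value at most $m$.
Every nest in $H$ has size $O(p\,(m+r_k)\log N)$.
\end{lemma}

\begin{proof}
Let $r=m+r_k$. Consider a nest of size $r$ whose cycles have total weight $W$, and let $D$ be the
interior of its innermost disc. We claim that $Q$, and the support of each flow, has weight at
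most $W$ in $D$.

In the union of $Q$ and the cycles, subdivide the edges in $D$. Delete the vertices in $D$ one at
a time, using Proposition~\ref{prop:irr}. A solution survives, and it weighs at most
$w(Q)-w(Q\cap D)+W$. As $Q$ is shortest, $w(Q\cap D)\leq W$.

For a flow $\Lambda$ of value $m'\leq m$, form a network from the cycles and the part of the
support outside $D$. The capacity of an edge or a non-terminal vertex is the amount that
$\Lambda$ sends through it, or $1$ if this amount is zero. A set $X$ of total capacity less than
$m'$ misses one of the cycles, say $C$. It also misses one of the $m'$ paths of a decomposition
of $\Lambda$. If this path enters $D$, shortcut it along $C$ between its first and its last
vertex on $C$. We see that $X$ is not a cut. So the network carries a flow of value $m'$. Its
penalty for loads is at most that of $\Lambda$, and the claim follows as for $Q$.

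Now split a nest of $H$ into consecutive groups of $r$ cycles. Let $W_j$ be the weight of $H$ in
the outermost closed disc of the $j$-th group. The claim, applied to group $j+1$, gives
$W_j\leq(p+1)(W_{j+1}-W_j)$. As $1\leq W_j\leq N$, there are $O(p\log N)$ groups.
\end{proof}

\subsection{Short curves}\label{sub:curves}

In this subsection $H$ is a subgraph of $G$ with maximum degree at most $d$ and no nest of size
$h$. The \emph{length} of a curve is its number of crossings with $H$. Let $D\subset\Sigma$ be a
sphere with holes. An arc in $D$ is \emph{essential} if it joins two different boundary curves,
or if it joins a boundary curve to itself and separates two others.

\begin{lemma}\label{lem:curves}
There is $K_0=O(dh)$ such that the following hold.
\begin{enumerate}
\item[(a)] If $4h+2$ disjoint cycles of $H$ go around an annulus without terminals, then a curve
of length at most $K_0$ goes around it between the first and the last of them.
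\item[(b)] Let $D$ have at least three boundary curves, and let $\delta$ be one of them. Possibly
after replacing $\delta$ by a parallel curve in $D$ of length at most $K_0$, and discarding the
annulus between the two, $D$ has an essential arc of length at most $K_0$ that starts on $\delta$.
\item[(c)] There is a pants decomposition whose curves have length $O(kK_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Omit the first and the last cycle and call the others $C_1,\ldots,C_{4h}$. Suppose that $H$
has $4h$ disjoint paths from $C_1$ to $C_{4h}$, numbered in cyclic order. Consider the disc
bounded by these two cycles and by the first and the last path. Take a point between the two
middle cycles and between the two middle paths. Any curve from this point to the boundary of the
disc meets at least $h$ of the cycles or at least $h$ of the paths. By planar duality the point
is surrounded by a nest of size $h$, a contradiction. So, by Menger's theorem, some curve around
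the annulus meets $H$ only in fewer than $4h$ vertices. Move it off these vertices.

(b) While $D$ contains $4h+2$ disjoint cycles parallel to $\delta$, replace $\delta$ using (a).
Each replacement removes a vertex from $D$, so the process stops. Let $U_j$ be the union of the
closures of the components of $D\setminus H$ that can be reached from $\delta$ with at most $j$
crossings.

Suppose that no essential arc of length at most $4j+2d$ starts on $\delta$. Then $U_j$ meets no
other boundary curve. Nor does it separate two of them. Otherwise it contains a closed curve that
separates them. Joining each component visited by this curve to $\delta$, we write the curve,
modulo $2$, as a sum of paths with both ends on $\delta$ and of length at most $2j+d$. One of
these paths separates the two boundary curves modulo $2$. Either erasing its loops, or keeping
one simple loop with a doubled stem, gives an essential arc of length at most $4j+2d$.

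Hence the frontier of $U_j$ contains a cycle of $H$ parallel to $\delta$. The cycles obtained for
$j=d,2d,\ldots$ are disjoint, because $U_{j+d}$ contains a neighbourhood of $U_j$. There are
fewer than $4h+2$ of them, so the required arc exists.

(c) Start with the sphere minus tiny discs around the terminals. As long as some piece has at
least four boundary curves, apply (b) to it. A neighbourhood of the arc and of the boundary
curves it meets is a pair of pants, which we remove. Each step increases the total length of the
boundary by at most $3K_0$, and there are at most $2k$ steps. The essential curves that appear,
one from each isotopy class, form a pants decomposition.
\end{proof}

\subsection{Bounding the twist}\label{sub:twist}

In this subsection we show that $Q$ winds around a curve about as often as a suitable reference
flow does.

Let $\rho$ be the homomorphism of $Q$ and $f$ its valid labelling. Fix an essential curve
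$\gamma$ such that $m=\|\rho(\gamma)\|$ is positive and small, and terminals $u,v$ on different
sides of $\gamma$. Let $\Lambda$ be the reference flow for $(u,v,m)$, let $y$ be its potential,
and let $\lambda$ be a level path of $y$. As $\Lambda$ is acyclic, $\lambda$ is a path of $G$.
Let $H$ be the union of $Q$ and the support of $\Lambda$. By Lemma~\ref{lem:nest}, we can apply
Lemma~\ref{lem:curves} to $H$ with small $d$ and $h$. Choose a small $K\geq m$ such that each
curve provided by that lemma crosses $Q$ and $\Lambda$ at most $K$ times in total, counting
multiplicities. Call curves with this property \emph{short}.

The element $\rho(\gamma)$ translates a line of $T$, its \emph{axis}, by $m$. We identify the
vertices of the axis with $\Z$. For a face $F$, let $x(F)$ be the vertex of the axis nearest to
$f(F)$, and let $b(F)$ be the distance between the two. Let $A$ be an annulus without terminals
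whose core is isotopic to $\gamma$. We orient the axis so that, on the universal cover of $A$,
both $x$ and $y$ increase by $m$ with each turn. Then $\theta=x-y$ is a function on $A$. On a
short curve around $A$ we have $b\leq K$, and $\theta$ varies by at most $K$.

A path \emph{traverses} an annulus if it lies in it and joins its boundary curves. Some curve
around $A$ crosses each traversing component of $Q\cap A$ once and meets no other component. So
there are at least $m$ traversing components.

\begin{lemma}\label{lem:annulus}
If both boundary curves of $A$ are short, then the values of $\theta$ on them differ by a small
amount.
\end{lemma}

\begin{proof}
Around a vertex, $\theta$ varies by at most $m+1$. If $j$ lies strictly between the ranges of
$\theta$ on two disjoint curves around $A$, then the boundary of $\{\theta\geq j\}$ contains a
cycle of $H$ between them that goes around $A$. Such cycles are disjoint when the values of $j$
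differ by at least $m+2$.

Using Lemma~\ref{lem:curves}(a), insert disjoint short curves in $A$ until no two consecutive
ones have $4h+2$ disjoint cycles around $A$ between them. The values of $\theta$ on consecutive
curves then differ by a small amount.

Let $p_0=\lceil c\,m\log N\rceil$ for a large absolute constant $c$, and let $p=2p_0+1$. If the
lemma fails, we can select $p+1$ of the curves so that they bound consecutive annuli
$B_1,\ldots,B_p$, the \emph{blocks}, with the following property. On the lower boundary of each
block, all values of $\theta$ exceed those on its upper boundary by at least $18K$. Here we
picture $B_1$ on top.

Spread the weight of each edge uniformly along it. Let $q(i,j)$ be the weight of $Q$ in
$B_i\cup\cdots\cup B_j$. Let $\ell(i,j)$ be the weight of $\Lambda$ there, counting
multiplicities. Put $q_i=q(i,i)$. Each block contains two disjoint cycles that $Q$ must cross,
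so $q_i\geq1$.

\medskip\noindent\emph{Claim 1.} Let $i<j$, and let $R$ consist of $m$ disjoint subpaths of $Q$
that traverse $B_i\cup\cdots\cup B_j$. Let $B=B_{i+1}\cup\cdots\cup B_{j-1}$. Then
$\osc_z y\leq1$ for every vertex $z$ in $B$, and
\[
\ell(i+1,j-1)\leq w(R\cap B)+q_i+q_j .
\]

\noindent\emph{Proof.} Let $x'$ number consecutively the strips between the lifts of $R$. The
difference $x'-x$ is constant alongside a path of $R$, and it varies by at most $2K$ on a short
curve. Hence $x'-y$ is also larger on the lower boundary of each of these blocks than on its
upper boundary. For suitable integers $c_1,c_2$, the following formulas therefore agree on the
common boundaries and define a potential:
\[
\begin{gathered}
y\ \text{ above }B_i,\qquad \max(y,\,x'-c_1)\ \text{ in }B_i,\qquad x'-c_1\ \text{ in }B,\\
\min(x'-c_1,\,y+c_2)\ \text{ in }B_j,\qquad y+c_2\ \text{ below }B_j .
\end{gathered}
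\]
At each vertex its oscillation is at most $\max(1,\osc_z y)$, and in $B$ it is at most $1$. Its
edge cost is at most that of $y$ plus $w(R\cap B)+q_i+q_j-\ell(i+1,j-1)$, and this increase is at
most $N$. Both statements now follow from Observation~\ref{obs:pot}.

\medskip
In particular, $\osc_z y\leq1$ throughout $B_2,\ldots,B_{p-1}$.

\medskip\noindent\emph{Claim 2.} If $2\leq i<j\leq p-1$, then $q(i+1,j-1)\leq\ell(i,j)$.

\smallskip\noindent\emph{Proof.} We change $f$ on the cover of $B_i\cup\cdots\cup B_j$. Choose
$c_1$ with $\theta+b\leq c_1$ on the upper boundary of $B_i$ and $\theta\geq c_1$ on its lower
boundary. Regard $x+b$ as the height of $f(F)$ on the ray from $f(F)$ to the end $-\infty$ of the
axis. In $B_i$, move $f(F)$ along this ray to height $\min(x+b,\,y+c_1)$. On the upper boundary
nothing changes. On the lower boundary the new label is the vertex $y+c_1$ of the axis.

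In $B_{i+1},\ldots,B_{j-1}$, use the vertex $y+c_1$ of the axis as the label.

Choose an integer $c_2$ with $\theta-c_2m\leq c_1$ on the upper boundary of $B_j$ and
$\theta-b-c_2m\geq c_1$ on its lower boundary. In $B_j$ start from $\rho(\gamma)^{-c_2}f(F)$.
Regard $x-c_2m-b$ as its height on the ray to the end $+\infty$, and move it along this ray to
height $\max(x-c_2m-b,\,y+c_1)$. The result is $y+c_1$ on the upper boundary and
$\rho(\gamma)^{-c_2}f(F)$ on the lower one.

The old labels around a vertex lie on one edge of $T$, hence on one ray to either end. Also
$\osc_z y\leq1$. So the new labels around a vertex lie on one edge too. The construction commutes
with turns around the annulus, and it preserves the colours of the edges that cross the two outer
boundaries. As in Observation~\ref{obs:lab}, the new colouring, together with $Q$ outside the
annulus, contains a solution. This solution uses only edges of $Q$ and $\Lambda$, and in
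$B_{i+1},\ldots,B_{j-1}$ only edges of $\Lambda$. It is not lighter than $Q$, which proves the
claim.

\medskip
Suppose that $m+1$ disjoint subpaths of $Q$ traverse $B_1\cup\cdots\cup B_{p_0}$. Let
$2\leq i<j\leq p_0-1$. Apply Claim~1 to $B_{i-1},\ldots,B_{j+1}$ and to the $m$ subpaths that are
lightest in $B_i\cup\cdots\cup B_j$. With $S=q(i+1,j-1)$ and $S'=q(i-1,j+1)$, Claim~2 gives
\[
S\leq\ell(i,j)\leq\frac{m}{m+1}\,S'+(S'-S),
\qquad\text{that is,}\qquad S'\geq\Bigl(1+\frac1{2m+1}\Bigr)S .
\]
Start with a central block and add two blocks on each side repeatedly. The weight eventually
exceeds $N$, by the choice of $p_0$. This is impossible, and the same holds for the last $p_0$
blocks.

It follows that exactly $m$ components of $Q\cap(B_1\cup\cdots\cup B_p)$ traverse this annulus,
and that no other component meets the middle block $B=B_{p_0+1}$. A curve that crosses just these
$m$ components reads a word of length $m=\|\rho(\gamma)\|$. So all labels in $B$ lie on the axis.

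Choose $c_1$ with $\theta\leq c_1$ on the upper boundary of $B$ and $\theta\geq c_1+m$ on the
lower one. Let $\psi=\min(m,(\theta-c_1)^+)$ in $B$, with $\psi=0$ above $B$ and $\psi=m$ below
it. In $B$ we have
\[
x-\psi=\operatorname{median}(x-m,\,x,\,y+c_1),\qquad
y+\psi=\operatorname{median}(y,\,y+m,\,x-c_1),
\]
so both functions have oscillation at most $1$ at each vertex of $B$. Thus $y+\psi$ is a
potential with the same penalty as $y$. Also $x-\psi$ defines, as in Claim~2, a coloured subgraph
that contains a solution. On each edge in $B$, $\Delta\psi$ lies between $0$ and
$\Delta x-\Delta y$, whence
\[
|\Delta(x-\psi)|+|\Delta(y+\psi)|\leq|\Delta x|+|\Delta y| .
\]
Sum this with the weights and with the secondary weights. By Observation~\ref{obs:pot}, the
coloured subgraph is no worse than $Q$, so it equals $Q$. Then $\psi$ changes only across $Q$.
But a curve running alongside $Q$ joins the two boundaries of $B$, where $\psi=0$ and $\psi=m$
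respectively. This contradiction proves the lemma.
\end{proof}

\begin{lemma}\label{lem:twist}
For every path $\alpha$ of $Q$ with $i(\alpha,\gamma)>0$, the number
$|\tw_\gamma(\alpha,\lambda)|$ is small.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:twist}, it suffices to find a closed curve $\mu$ with $i(\mu,\gamma)>0$
such that $i(\mu,\alpha)$ and $i(\mu,\lambda)$ are small. Take the pants decomposition of
Lemma~\ref{lem:curves}(c) for $H$. If one of its curves has positive intersection number with
$\gamma$, let $\mu$ be that curve.

Otherwise $\gamma$ is isotopic to one of its curves. Apply Lemma~\ref{lem:curves}(b) on each side
of that curve, with tiny discs removed around the terminals. We obtain an annulus $A$ with short
boundary curves $\delta_1,\delta_2$. Outside $A$ we obtain essential arcs of small length that
start on $\delta_1$ and on $\delta_2$. If such an arc ends at the disc of a terminal, replace it
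by an arc that follows it, goes around that disc and returns. The new arc is essential, as the
same side contains another terminal.

Join the two arcs into a closed curve $\mu$, using parts of $\delta_1,\delta_2$ and two parallel
arcs that run through $A$ alongside a traversing component of $Q\cap A$. Then $i(\mu,\gamma)=2$,
and $\mu$ crosses $Q$ a small number of times.

Alongside a lifted component of $Q\cap A$ the function $x$ is constant. Alongside a lifted
component of $\lambda\cap A$ the function $y$ is within $m$ of a constant. Along $\delta_1$ and
$\delta_2$ both functions grow by $m$ per turn, up to an error of $K$. By
Lemma~\ref{lem:annulus}, the traversing components of $\lambda\cap A$ and of $Q\cap A$ therefore
wind around $A$ equally often, up to a small error. The other components of $\lambda\cap A$ are
homotopic into the boundary. So each of the at most $K$ components of $\lambda\cap A$ is
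homotopic, with its ends fixed, to a path that crosses $\mu$ a small number of times. Outside $A$
the number of crossings is small as well.
\end{proof}

\subsection{Existence of a short list}\label{sub:list}

We can now combine the lemmas of this section.

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Let $Y$ be the union of the shortest paths from $s_1$ to the other terminals. By our
tie-breaking, $Y$ is a tree, and these paths are reference flows of value $1$. Apply
Lemmas~\ref{lem:nest} and~\ref{lem:curves}(c) to $Q\cup Y$. They give a small number $L$ and a
pants decomposition $\gamma_1,\ldots,\gamma_{2k-3}$ that crosses $Q\cup Y$ at most $L$ times. The
algorithm makes the following three choices in all possible ways.

\smallskip\noindent\emph{The pants decomposition.} Triangulate the sphere, with the terminals as
vertices, by $6k-6$ arcs that stay close to $Y$ and pass along each edge of $Y$ at most twice.
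For this, draw a closed curve through the terminals around $Y$ and add a fan of diagonals on each
side of it. The pants decomposition crosses these arcs $O(kL)$ times. A system of essential
curves is determined by its intersection numbers with the arcs, and can be drawn from them. So
there are $(kL)^{O(k)}$ choices.

\smallskip\noindent\emph{The solution up to twists.} We use Dehn--Thurston
coordinates~\cite{PH}. In a pair of pants, a system of essential arcs is determined by its
numbers of ends on the three boundary curves. Hence $Q$ is determined, up to twists along the
$\gamma_j$, by the numbers $n_j=i(Q,\gamma_j)\leq L$ and, for each $j$ with $n_j>0$, by one of
$n_j$ ways of gluing the ends along $\gamma_j$. So we can list $L^{O(k)}$ arc systems such that,
for one of them, $Q_0$ say, $Q$ is isotopic to $\prod_j\tau_{\gamma_j}^{t_j}(Q_0)$ for some
integers $t_j$.

\smallskip\noindent\emph{The twists.} Compute $m_j=\|\rho(\gamma_j)\|\leq L$, which is the same
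for $Q_0$ and for $Q$. If $m_j=0$, then $t_j$ does not affect the homology class, and we take
$t_j=0$. Otherwise choose terminals $u,v$ on different sides of $\gamma_j$, and compute a level
path $\lambda_j$ of the reference flow for $(u,v,m_j)$. Let $\beta_j$ be an arc of $Q_0$ with
$i(\beta_j,\gamma_j)>0$. By Lemma~\ref{lem:twist} and Proposition~\ref{prop:twist}, the number
$|t_j+\tw_{\gamma_j}(\beta_j,\lambda_j)|$ is small. This leaves a small number of choices for
$t_j$.

\smallskip
In total there are $(2^k\log N)^{O(k)}$ choices, and one of them yields the homology class of
$Q$. All curves and exponents involved have size polynomial in $N$ and $2^k$. So each choice is
processed in time polynomial in these two numbers.
\end{proof}

\section{An algorithm for \PSDP}\label{sec:algo}

In this section we find a cheapest valid labelling for a given homology class, and deduce
Theorem~\ref{thm:algo}. We first solve a half-integral relaxation. Rounding it turns out to be a
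problem on a plane graph with $O(k)$ odd faces, which we treat first.

\subsection{Plane graphs with few odd faces}

Let $J$ be a plane multigraph in which each edge $e=uv$ has a sign at each end,
$\sigma_{e,u},\sigma_{e,v}\in\{\pm1\}$. An edge is \emph{odd} if its two signs are equal. A face
is \emph{odd} if its boundary passes through odd edges an odd number of times. For
$x\in\mathbb R^{V(J)}$ put $\delta_e(x)=(\sigma_{e,u}x_u+\sigma_{e,v}x_v)/2$. Given rational
numbers $a_e,b_e\geq0$ and $c_u$, define
\[
\Psi(x)=\sum_e\bigl(a_e\,\delta_e(x)^++b_e\,\delta_e(x)^-\bigr)+\sum_u c_ux_u .
\]

\begin{lemma}\label{lem:odd}
If $J$ has at most $t$ odd faces, then $\Psi$ can be minimized over $\{\pm1\}^{V(J)}$ in $2^t$
times polynomially many steps.
\end{lemma}

\begin{proof}
Minimizing $\Psi$ over $[-1,1]^{V(J)}$ is the standard linear relaxation of a quadratic binary
problem. By~\cite{HHS}, we can compute an optimum of the relaxation in $\{-1,0,1\}^{V(J)}$, and
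some optimum over $\{\pm1\}^{V(J)}$ agrees with it on its non-zero coordinates. Fix these
coordinates and delete the corresponding vertices. The terms of their edges become affine, and
the number of odd faces does not grow.

Now $0$ minimizes the relaxation. By linear programming duality, there are
$\nu_e\in[-b_e,a_e]$ such that $\sum_e\nu_e\delta_e(x)+\sum_uc_ux_u$ vanishes identically.
Subtracting this expression from $\Psi$, we may assume that all $c_u$ are zero. We may then also
assume that $J$ is connected. Call $x$ an \emph{odd vector} if all its entries are odd integers.
Replacing the entries of an odd vector by their signs does not increase $\Psi$. So it is enough
to minimize over odd vectors.

Let $\hat J$ be the double cover of $J$ with vertices $(u,\pm1)$, in which $e=uv$ lifts to the
directed edges
\[
e'\colon(v,-\sigma_{e,v})\to(u,\sigma_{e,u}),\qquad e''\colon(u,-\sigma_{e,u})\to(v,\sigma_{e,v}).
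\]
It inherits the rotation system of $J$. An even face lifts to two faces and an odd face to one.
The function $\hat x(u,\epsilon)=\epsilon x_u/2$ increases by $\delta_e(x)$ along both $e'$ and
$e''$.

For $y\colon E(\hat J)\to\Z$, the \emph{curl} of $y$ at a face is its signed sum along the
boundary. Call $y$ \emph{admissible} if both of the following hold.
\begin{itemize}
\item There is an odd vector $x$ with $y(e')+y(e'')=\delta_e(x)$ for all $e$.
\item The curl of $y$ is $0$ at lifts of even faces and $\pm1$ at lifts of odd faces.
\end{itemize}
Let $\hat\Psi(y)$ be the sum of $a_e\,y(\hat e)^++b_e\,y(\hat e)^-$ over all edges $e$ and both
of their lifts $\hat e$. Then $\Psi(x)\leq\hat\Psi(y)$.

\medskip\noindent\emph{Claim 1.} For every $x\in\{\pm1\}^{V(J)}$ there is an admissible $y$ with
$\hat\Psi(y)=\Psi(x)$.

\smallskip\noindent\emph{Proof.} Call $e$ a \emph{wall} if $\delta_e(x)\neq0$. Direct the dual of
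each lifted wall so that the end with the larger value of $\hat x$ is on its left. The two lifts
of a wall then project to opposite directions. Along the boundary of a lifted face, the duals of
the walls alternately enter and leave the face. A face of $J$ has an odd number of walls on its
boundary exactly if it is odd.

In each face of $J$, pair up consecutive walls, leaving one out if the face is odd. The pairs
link the duals of the walls into open and closed trails. Direct each trail arbitrarily. For each
wall $e$, let $y$ be $\delta_e(x)$ on the lift whose direction agrees with its trail, and let $y$
be zero on all other edges. The chosen lifts of two paired walls enter and leave the same lifted
face. So only the unpaired walls contribute to the curl, and $y$ is as required.

\medskip\noindent\emph{Claim 2.} If $y_0$ is admissible, then the admissible functions with the
same curl are exactly the functions $y_0+dp$ with $p\colon V(\hat J)\to\Z$. Here $dp$ is the
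increase of $p$ along each edge.

\smallskip\noindent\emph{Proof.} Adding $dp$ preserves the curl and changes $x_u$ by
$2(p(u,1)-p(u,-1))$. So it preserves admissibility.

Conversely, let $y$ be admissible with the same curl as $y_0$, and regard $z=y-y_0$ as a
$1$-cochain. Let $\iota$ exchange the two sheets. It maps $e'$ to the reverse of $e''$. Hence
$z-\iota^*z$ takes the value $z(e')+z(e'')$ on both lifts of $e$, so it equals
$d(\hat x-\hat x_0)$, where $x,x_0$ are the odd vectors of $y,y_0$. The cochain $z+\iota^*z$ is
the lift of a cochain on $J$. The latter sums to zero around every face, because $z$ has zero
curl. As $J$ is planar, it is a coboundary. Adding the two, we see that $2z$ sums to zero along
every closed walk. So $z=dp$ for an integer function $p$.

\medskip
There are at most $2^t$ possible curls. For each of them, finding an admissible $y_0$ amounts to
solving linear equations over the integers. Minimizing $\hat\Psi(y_0+dp)$ over integer $p$ is a
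linear program with a totally unimodular matrix. Both tasks take polynomial time. By the two
claims, the best function found yields an optimal odd vector.
\end{proof}

\subsection{Cheapest labellings in a homology class}

Let $T^*$ be the set of vertices and edge midpoints of $T$. We use the following result.

\begin{proposition}[\cite{Hir,TZ}]\label{prop:hirai}
Let $\Phi$ be a function on $(T^*)^V$ given as a sum of terms $\eta(\dist(f(u),a\,f(v)))$. In
each term $u,v\in V$, $a\in\F_k$, and $\eta$ is convex, non-decreasing and linear between
consecutive integers.
\begin{enumerate}
\item[(i)] If $f$ is not a minimizer, then $\Phi$ can be decreased either by moving some
coordinates from vertices to adjacent midpoints, or by moving some coordinates from midpoints to
adjacent vertices. A best move of each kind can be found in polynomial time.
\item[(ii)] For every minimizer $f^*$, some minimizer of $\Phi$ over $V(T)^V$ is at distance at
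most $1/2$ from $f^*$ in each coordinate.
\end{enumerate}
\end{proposition}

Hirai~\cite{Hir} shows that such terms with $a=1$ are L-convex. Automorphisms of $T$ commute with
the discrete midpoint operations that define L-convexity, so $\Phi$ is L-convex too. Statements
(i) and (ii) are his optimality criterion and his persistency theorem for L-convex functions.
Finding a best move means minimizing a sum of $k$-submodular terms of arity at most two, which
linear programming does~\cite{TZ}.

\begin{lemma}\label{lem:class}
Given an arc system with homomorphism $\rho$, one can find a valid $\rho$-labelling of minimum
cost, or report that there is none, in $2^{O(k)}$ times polynomially many steps. The polynomial
is in $N$ and the size of the drawing.
\end{lemma}

\begin{proof}
A $\rho$-labelling is determined by its values on one lift of each face of $G$. We allow values
in $T^*$. Let $M=2N+2$. Let $\Phi(f)$ be the cost of $f$ plus the \emph{penalty}
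$M\sum(\dist(f(F),f(F'))-1)^+$. The sum ranges over the pairs of faces around one fixed lift of
each non-terminal vertex. A vertex-valued labelling is valid exactly if its penalty is zero, and
then $\Phi\leq N$.

The function $\Phi$ is half-integral and its initial value is polynomially bounded. So
Proposition~\ref{prop:hirai}(i) yields a minimizer $f^*$ in polynomial time. If $\Phi(f^*)>N$,
there is no valid labelling. Otherwise $f^*$ has zero penalty. By
Proposition~\ref{prop:hirai}(ii), it remains to round each midpoint label of $f^*$ to an end of
its edge in the best valid way.

\medskip\noindent\emph{Drawing $f^*$.} The labels around a non-terminal vertex $z$ are at
distance at most $1$ from each other. So they are within $1/2$ of some point of $T^*$, the
\emph{centre} of $z$. If all labels are equal, we take that label as the centre. A \emph{fan} at
$z$ is a maximal run of consecutive faces that have the same label, different from the centre.

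Along each edge of $G$, draw one strand for each half-edge of $T$ between the labels of its two
faces. Near $z$, join the two strands that bound a fan by a \emph{cap}. We obtain disjoint
curves, closed or ending at terminals, with two ends at each terminal. A curve has \emph{sign}
$+1$ if its half-edge contains the tail of its edge, and $-1$ otherwise. Each curve has a
\emph{half region}, labelled by midpoints, on one side, and a region labelled by vertices on the
other.

Suppose that the centre of $z$ is a vertex of $T$ and that $z$ has $s_z\geq2$ caps. Join each two
cyclically consecutive caps by a \emph{rung} drawn near $z$. If $s_z=2$, draw only one rung. All
rungs are disjoint. The curves and rungs cut the sphere into \emph{cells}. Let $r(C)$ be the
number of sides of rungs on the boundary of a cell $C$. If there are $R$ rungs, the drawing has
$2k+2R$ nodes and $2k+3R$ arcs, apart from closed curves without nodes. Euler's formula gives
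\begin{equation}\label{eq:euler}
\sum_C\bigl(2\chi(C)-r(C)\bigr)=4 .
\end{equation}

\noindent\emph{Claim.} If a cell $C$ is a disc and $r(C)\leq1$, then there is a terminal on its
boundary.

\smallskip\noindent\emph{Proof.} Otherwise $C$ is bounded by one closed curve, or by a piece of
one curve and a rung. In the first case delete the curve. In the second, replace the piece by the
rung, which merges two consecutive caps into one. In both cases, give the faces in $C$ the label
found on the other side of the curve. As $C$ is a disc in $\Sigma$, this is again a
$\rho$-labelling. At each vertex the remaining caps still border a common region, so the penalty
remains zero. The deleted part runs along at least one edge, so the cost drops. This contradicts
the minimality of $f^*$.

\medskip
At most $4k$ cells have a terminal on their boundary. By the claim, only they can contribute a
positive amount to~\eqref{eq:euler}, at most $2$ each. So the negative terms of~\eqref{eq:euler}
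add up to at least $-8k$. If $s_z\geq3$, the rungs at $z$ enclose a cell that contributes
$2-s_z$. We conclude the following.
\begin{enumerate}
\item[(A)] The sum of $s_z-2$ over the vertices with rungs is at most $8k$.
\item[(B)] All but at most $12k$ cells have no terminal on their boundary and are either discs
with $r(C)=2$ or annuli with $r(C)=0$.
\end{enumerate}

\noindent\emph{Rounding $f^*$.} For each face $F$ of $G$ labelled by a midpoint, let $x_F=1$ if
it is rounded to the head of its edge, and $x_F=-1$ if it is rounded to the tail. If the two
faces beside an edge $e$ are labelled by the same midpoint, then $e$ costs
$w(e)|x_F-x_{F'}|/2$. The cost of every other edge is affine in the variables.

Validity imposes no condition at a vertex whose centre is a midpoint. Suppose that the centre of
$z$ is a vertex of $T$. A face $F$ in a fan whose cap has sign $\sigma$ moves away from the
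centre exactly if $\sigma x_F=1$. The condition at $z$ is that all faces that move away have the
same label in $f^*$. We impose it as follows.

If $s_z\geq3$, we guess the label that may move away, and add $M(1+\sigma x_F)$ for each face in
a fan with another label. By (A), there are at most $3^{8k}$ guesses in total.

If $s_z=2$ and the two fans have different labels, let $\sigma_1,\sigma_2$ be the signs of their
caps. We introduce a variable $\xi_z\in\{\pm1\}$. We add $M(\sigma_1x_F-\xi_z)^+$ for each face
$F$ of the first fan and $M(\sigma_2x_F+\xi_z)^+$ for each face $F$ of the second. In all
remaining cases the condition holds automatically.

Up to a constant, the resulting objective has the form $\Psi$ of Lemma~\ref{lem:odd}. Its graph
$J$ is plane. The edges between faces are dual edges of $G$. They are even, and they lie in half
regions. The variable $\xi_z$ is placed on the rung at $z$, and its edges follow the rung into
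the two fans. Thus $J$ is drawn in the union $Z$ of the closed half regions and the rungs.

Call a rung \emph{odd} if the two curves that it joins have the same sign. A closed walk in $J$
has an odd number of odd edges exactly if it crosses odd rungs an odd number of times. The
components of the complement of $Z$ are cells. Modulo $2$, the boundary of a face of $J$ is
homologous in $Z$ to the sum of the boundaries of the components that the face contains. So every
odd face of $J$ contains a cell with an odd number of sides of odd rungs.

In a disc as in (B), both rungs join the same two curves, so they have the same parity. An
annulus as in (B) has no rungs. Hence $J$ has at most $12k$ odd faces. We apply
Lemma~\ref{lem:odd} for each guess and keep the best result. It is a cheapest valid labelling if
its value is at most $N$. Otherwise there is no valid labelling.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
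Compute the list of Theorem~\ref{thm:list} and apply Lemma~\ref{lem:class} to each of its
members. Convert each valid labelling found into a solution, using Observation~\ref{obs:lab}.
Output the lightest of these solutions, or report that there is no solution if none was found.

If a solution exists, then the class of a shortest one is in the list. By
Observation~\ref{obs:lab}, the solution obtained from this class is shortest too. The running
time is $(2^k\log N)^{O(k)}\cdot2^{O(k)}\cdot N^{O(1)}=2^{O(k^2)}\cdot N^{O(1)}$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AKKLST} I. Adler, S. G. Kolliopoulos, P. K. Krause, D. Lokshtanov, S. Saurabh, D. M.
Thilikos. Irrelevant vertices for the planar disjoint paths problem. \emph{J. Combin. Theory Ser.
B} 122 (2017), 815--843.
\bibitem{BH} A. Bj\"orklund, T. Husfeldt. Shortest two disjoint paths in polynomial time.
\emph{SIAM J. Comput.} 48 (2019).
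\bibitem{Bus} P. Buser. \emph{Geometry and Spectra of Compact Riemann Surfaces}. Birkh\"auser, 1992.
\bibitem{COO} K. Cho, E. Oh, S. Oh. Parameterized algorithm for the disjoint path problem on
planar graphs: exponential in $k^2$ and linear in $n$. \emph{SODA} 2023.
\bibitem{COW} K. Cho, E. Oh, S. Wiederrecht. Linear-time FPT algorithm for surface disjoint paths
via surface cutting. arXiv:2609.29324.
\bibitem{CS} \'E. Colin de Verdi\`ere, A. Schrijver. Shortest vertex-disjoint two-face paths in
planar graphs. \emph{ACM Trans. Algorithms} 7 (2011).
\bibitem{CFHJW} M. Conforti, S. Fiorini, T. Huynh, G. Joret, S. Weltge. The stable set problem in
graphs with bounded genus and bounded odd cycle packing number. \emph{SODA} 2020.
\bibitem{CMPP} M. Cygan, D. Marx, M. Pilipczuk, M. Pilipczuk. The planar directed
$k$-vertex-disjoint paths problem is fixed-parameter tractable. \emph{FOCS} 2013; arXiv:1304.4207.
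\bibitem{DIKM} S. Datta, S. Iyer, R. Kulkarni, A. Mukherjee. Shortest $k$-disjoint paths via
determinants. \emph{FSTTCS} 2018.
\bibitem{HHS} P. L. Hammer, P. Hansen, B. Simeone. Roof duality, complementation and persistency
in quadratic 0--1 optimization. \emph{Math. Program.} 28 (1984).
\bibitem{Hir} H. Hirai. L-extendable functions and a proximity scaling algorithm for minimum cost
multiflow problem. \emph{Discrete Optim.} 18 (2015).
\bibitem{KS} Y. Kobayashi, C. Sommer. On shortest disjoint paths in planar graphs. \emph{Discrete
Optim.} 7 (2010).
\bibitem{LMPSZ} D. Lokshtanov, P. Misra, M. Pilipczuk, S. Saurabh, M. Zehavi. An exponential time
parameterized algorithm for planar disjoint paths. \emph{STOC} 2020.
\bibitem{MMPS} M. Mari, A. Mukherjee, M. Pilipczuk, P. Sankowski. Shortest disjoint paths on a
grid. \emph{SODA} 2024.
\bibitem{MM} H. A. Masur, Y. N. Minsky. Geometry of the complex of curves II: hierarchical
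structure. \emph{Geom. Funct. Anal.} 10 (2000).
\bibitem{PH} R. C. Penner, J. L. Harer. \emph{Combinatorics of Train Tracks}. Princeton
University Press, 1992.
\bibitem{PSW} M. Pilipczuk, G. Stamoulis, M. W{\l}odarczyk. Planar disjoint shortest paths is
fixed-parameter tractable. arXiv preprint, 2025.
\bibitem{RS} N. Robertson, P. D. Seymour. Graph minors XIII. The disjoint paths problem.
\emph{J. Combin. Theory Ser. B} 63 (1995).
\bibitem{Sch} A. Schrijver. Finding $k$ disjoint paths in a directed planar graph. \emph{SIAM J.
Comput.} 23 (1994), 780--788.
\bibitem{TZ} J. Thapper, S. \v{Z}ivn\'y. The power of linear programming for valued CSPs.
\emph{FOCS} 2012.
\end{thebibliography}

\end{document}
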